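\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[ruled]{algorithm2e}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\high}{high}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{An $O(n^{\eps})$-Approximation for Shortest Path Interdiction\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In shortest path interdiction, we are given an $n$-vertex graph with lengths and interdiction costs on its edges, two vertices $s$ and $t$, and a budget $B$. The task is to delete edges of total cost at most $B$ so as to maximize the distance from $s$ to $t$. The problem has been studied for over forty years, but its approximability has remained wide open. The Unique Games Conjecture rules out constant factors, while to our knowledge no factor $n^{1-\Omega(1)}$ has been achieved.

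We present, for every fixed $\eps>0$, an $O(n^\eps)$-approximation that runs in quasi-polynomial time. It never exceeds the budget, and it handles directed and undirected graphs with arbitrary lengths and costs. In particular, no polynomial approximation factor is NP-hard to achieve, unless NP has quasi-polynomial-time algorithms. The algorithm rounds a Sherali--Adams relaxation by alternating between two operations. One reduces correlations and uses up a little of the budget, and the other wins budget back by giving up distance.
\end{abstract}

\section{Introduction}

An interdiction problem asks how much the optimal value of a network optimization problem can be worsened by destroying a limited part of the network. In \emph{shortest path interdiction}, the input is a directed or undirected multigraph on $n$ vertices with edge set $E$, vertices $s$ and $t$, lengths $\ell:E\to\mathbb{Z}_{\ge0}$, interdiction costs $c:E\to\mathbb{Z}_{>0}$, and a budget $B\in\mathbb{Z}_{>0}$. A set $R\subseteq E$ with $c(R)\le B$ is an \emph{interdiction set}, and $\val(R)$ is the $s$-$t$ distance after deleting $R$. We seek an interdiction set of maximum value, and denote this value by $\OPT$. The unit-cost case is known as the \emph{$k$ most vital arcs problem}~\cite{CS82,BGV89}. A continuous version was solved by Fulkerson and Harding in 1977~\cite{FH77}, and the discrete version is a standard model in operations research~\cite{IW02}.

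For the interdiction of minimum spanning trees, approximability is by now well understood. Zenklusen~\cite{Zen15} obtained the first constant factor, Linhares and Swamy~\cite{LS17} lowered it to $4$, and Luo, Wang, Wang, and Yu~\cite{LWWY26} recently reached $2+\eps$, which is essentially optimal under the Small Set Expansion Hypothesis. This line of work starts from the fact that the weight of a minimum spanning tree is supermodular in the set of deleted edges.

Distances lack this property, and for shortest paths there has been no comparable progress. Factors below $2$ are NP-hard to achieve~\cite{Kha08}, and Lee~\cite{Lee17} extended this to all constant factors under the Unique Games Conjecture. On the algorithmic side, a factor of $n-1$ is easy: find the largest $w$ for which the budget suffices to separate $s$ from $t$ in the subgraph of edges shorter than $w$. We are not aware of any previous algorithm with factor $n^{1-\Omega(1)}$, even for unit costs and even in quasi-polynomial time. It thus remained possible that the problem is as hard to approximate as maximum clique. We show that it is not, unless NP has quasi-polynomial-time algorithms.

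\subsection{Our results and techniques}

\begin{theorem}\label{thm:main}
For every fixed $\eps\in(0,1]$, there is a randomized algorithm for shortest path interdiction that always returns a set $R$ with $c(R)\le B$ and $\val(R)=\Omega(\OPT/n^\eps)$. Its expected running time is $2^{(\log n)^{O(1/\eps^2)}}$ times a polynomial in the input length.
\end{theorem}

The theorem also holds when vertices are interdicted instead of edges. Estimating $\OPT$ only requires solving linear programs, which can be done deterministically. This gives the following.

\begin{corollary}\label{cor:nohard}
Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{\mathrm{polylog}(n)})$, there is no $\eps>0$ for which it is NP-hard to approximate the optimal value of shortest path interdiction within a factor of $n^\eps$.
\end{corollary}

We do not obtain a polynomial running time, and we leave open whether this is possible.

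We describe a solution by distance labels, and start from a Sherali--Adams relaxation~\cite{SA90}, which provides consistent distributions of labels on all small vertex sets. There are two obstacles to rounding it.

The first is to make the labels deterministic. Conditioning on a few random variables removes correlations that are shared by a large part of the graph, as in global correlation rounding~\cite{BRS11,RT12}. It does little against correlations that live in many small neighborhoods. We therefore give every neighborhood its own independent copies of the fractional solution, condition these copies locally, and glue them together by a formula of maxima and minima. With $K^2$ conditionings per copy, this divides the total covariance of the solution by $K$, whatever the sizes of the neighborhoods are.

The second obstacle is the budget. Exceeding it by even a tiny fraction may already allow for disconnecting $s$ from $t$, so the gluing must be essentially free. We choose the formula such that its bias is the exact opposite of the bias of its dual, and flip a coin between the two. The cost then increases only by a second-order term, which we call \emph{conflict}. Roughly, it measures how often an edge is deleted in one copy while lying at an intermediate distance from $s$ in another. The key observation is that conflict can also be turned into savings: uncrossing independent copies, and keeping only a polylogarithmic fraction of the distance, lowers the cost in proportion to the conflict. Hence, either we can afford to reduce the covariance, or we can greatly increase the unused part of the budget.

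We made no attempt to optimize constants or exponents.

\subsection{Further related work}

In the \emph{length-bounded cut problem}, the distance is prescribed and the cost is minimized. Baier et al.~\cite{Bai10} gave an $O(n^{2/3})$-approximation for it; see~\cite{CK20} for small distances. Such guarantees permit overspending, and so do not carry over to interdiction. The description of length-bounded cuts by labels is known; see, e.g.,~\cite{Kol18}. Parameterized algorithms for shortest path interdiction are studied in~\cite{Baz19}. For the interdiction of maximum flows, an $O(n)$-approximation and a reduction from densest $k$-subgraph are given in~\cite{CZ15}.

Besides global correlation rounding, we borrow several ideas. Our formula is a localized version of the tribes function of Ben-Or and Linial~\cite{BL85}. The way it selects neighborhoods resembles clustering with exponential shifts~\cite{MPX13}. Playing global structure against small neighborhoods is in the spirit of the subexponential algorithm for unique games~\cite{ABS15}.

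\subsection*{Organization of the paper}

Section~\ref{sec:prelim} introduces labelings and their relaxation. Section~\ref{sec:outline} states our rounding theorem and reduces it to two operations. The first is treated in Section~\ref{sec:exchange}. The second is described in Section~\ref{sec:alg} and analyzed in Section~\ref{sec:analysis}. This settles the case of polynomially bounded costs. Section~\ref{sec:costs} deals with arbitrary costs and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We write $\log$ for the binary logarithm. The cases $\OPT=0$ and $\OPT=\infty$ are solved by minimum cut computations, so we exclude them. By adding isolated vertices, we assume that $n$ is large in terms of $\eps$.

A \emph{labeling instance} consists of a vertex set $V\ni s,t$, a set of \emph{hard arcs} with nonnegative integer lengths, and a set $F$ of \emph{soft arcs} with nonnegative costs $c$. Each soft arc $(u,v)$ is accompanied by a hard arc $(v,u)$ of length $0$. A \emph{labeling} of \emph{range} $L$ is a map $\pi:V\to\{0,\dots,L\}$ with $\pi(s)=0$, $\pi(t)=L$, and $\pi(v)\le\pi(u)+\ell$ for every hard arc $(u,v)$ of length $\ell$. In particular, $\pi(u)\le\pi(v)$ for every soft arc $(u,v)$. The soft arc is \emph{violated} if $\pi(u)<\pi(v)$. The cost of $\pi$ is the total cost of the violated soft arcs.

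\begin{lemma}\label{lem:reduce}
Let $\Delta>0$. In polynomial time one can compute a power of two $D$ with $n\le D=O(n)$ and a labeling instance with $n^{O(1)}$ vertices and arcs and positive integer costs, such that:
\begin{enumerate}
\item[(i)] if $\Delta\le\OPT$, then there is a labeling of range $5D$ and cost at most $B$;
\item[(ii)] any labeling of range $L\le 5D$ and cost at most $B$ yields an interdiction set of value at least $\Delta L/(10D)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D$ be the least power of two with $D\ge n$. Replace each undirected edge by two opposite arcs with its length and cost. Replace each length $\ell$ by $\lfloor 10D\ell/\Delta\rfloor$, discard arcs of new length at least $5D$, and merge parallel arcs of equal length, adding their costs. Finally, for each arc $(x,y)$, create a vertex $v$, a soft arc $(x,v)$ carrying its cost, a hard arc $(v,y)$ carrying its length, and a hard arc $(v,x)$ of length $0$.

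For (i), delete an optimal interdiction set, and let $\pi$ be the distance from $s$ in the rounded lengths, truncated at $5D$. Each remaining simple $s$-$t$ path has rounded length at least $10D-n$, so $\pi(t)=5D$. For the vertex $v$ on an arc $(x,y)$, put $\pi(v)=5D$ if $\pi(y)-\pi(x)$ exceeds the length of the arc, and $\pi(v)=\pi(x)$ otherwise. Only deleted edges are paid for, each in at most one direction. For (ii), delete the edges that correspond to violated soft arcs. Every remaining $s$-$t$ path has rounded length at least $L$.
\end{proof}

For vertex interdiction, one first splits each vertex into an arc of length $0$, and keeps the original edges as hard arcs only.

\paragraph{Pseudo-labelings.}
A \emph{pseudo-labeling} $\mu$ of range $L$ and \emph{level} $h\ge3$ consists of a probability distribution on $\{0,\dots,L\}^U$ for each $U\subseteq V$ with $|U|\le h$. These distributions agree on common subsets, and their supports satisfy all labeling constraints within $U$. We write $\mu(\cdot)$ for the probability of a statement about at most $h$ labels, and put $\cost(\mu)=\sum_{(u,v)\in F}c(u,v)\,\mu(\pi(u)<\pi(v))$. Pseudo-labelings are the solutions of a linear program of size $(|V|L)^{O(h)}$. A vertex is \emph{extreme} if its label lies in $\{0,L\}$ with probability one.

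The following operations produce pseudo-labelings, keep extreme vertices extreme, and need $(|V|L)^{O(h)}$ arithmetic steps.
\begin{itemize}
\item \emph{Conditioning} on a statement about one label. This lowers the level by one.
\item Taking the pointwise \emph{maximum} or \emph{minimum} of two pseudo-labelings, sampled independently on each set $U$. We write $\mu^{\vee T}$ and $\mu^{\wedge T}$ for the maximum and the minimum of $T$ independent copies of $\mu$.
\item \emph{Restricting} to a \emph{window} $[x,y]\subseteq[0,L]$ with integers $x<y$. This replaces $\pi$ by $\min\{y,\max\{x,\pi\}\}-x$, which has range $y-x$.
\end{itemize}
We also use a symmetry, the \emph{reflection}, which replaces $\pi$ by $L-\pi$, reverses all arcs, and swaps $s$ and $t$. It preserves costs and interchanges maxima and minima.

To track costs under restriction, we define the following sums over all soft arcs $e=(u,v)$:
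\begin{gather*}
\cut_\mu(\tau)=\sum c(e)\,\mu\big(\pi(u)<\tau\le\pi(v)\big),\\
\low_\mu(\tau)=\sum c(e)\,\mu\big(\tau=\pi(u)<\pi(v)\big),\qquad
\high_\mu(\tau)=\sum c(e)\,\mu\big(\pi(u)<\pi(v)=\tau\big).
\end{gather*}
They satisfy
\begin{equation}\label{eq:telescope}
\cut_\mu(\tau+1)-\cut_\mu(\tau)=\low_\mu(\tau)-\high_\mu(\tau),
\end{equation}
and the cost of the restriction of $\mu$ to $[x,y]$ is
\begin{equation}\label{eq:window}
\cut_\mu(y)+\sum_{x<\tau<y}\high_\mu(\tau)\;=\;\cut_\mu(x+1)+\sum_{x<\tau<y}\low_\mu(\tau).
\end{equation}

\paragraph{Covariances.}
By an \emph{event} we always mean one of the $|V|L$ statements $A_{v,\tau}=[\pi(v)\ge\tau]$ with $v\in V$ and $1\le\tau\le L$, viewed as a $0/1$ variable. The probability in the definition of $\cut_\mu(\tau)$ equals $\mu(A_{v,\tau})-\mu(A_{u,\tau})$. Hence $\cut_\mu(\tau)$ is a linear function of the probabilities of single events. We measure how far $\mu$ is from being a labeling by its \emph{total covariance}
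\[
\Phi(\mu)=\sum_{A,A'}|\Cov_\mu(A,A')|,
\]
where the sum is over all ordered pairs of events, including $A=A'$. Restriction only discards events, and so cannot increase $\Phi$.

The value of an event in a formula of maxima and minima is a monotone Boolean function of its values in the inputs. We use the following standard martingale identity for such functions. An input is \emph{pivotal} if flipping it changes the output.

\begin{lemma}\label{lem:cov}
Let $(X_1,Y_1),\dots,(X_m,Y_m)$ be independent pairs of $0/1$ variables, and let $f$ be a monotone Boolean function. Let $\alpha_i$ be the probability that input $i$ is pivotal for $f(X)$, given $X_1,\dots,X_{i-1}$, and define $\alpha_i'$ in the same way for $Y$. Then
\[
\Cov(f(X),f(Y))=\sum_{i=1}^m\E[\alpha_i\alpha_i']\Cov(X_i,Y_i).
\]
\end{lemma}
\begin{proof}
Reveal the pairs one at a time. The $i$th increments of the Doob martingales of $f(X)$ and $f(Y)$ are $\alpha_i(X_i-\E X_i)$ and $\alpha_i'(Y_i-\E Y_i)$. Increments with different indices are uncorrelated, and $(\alpha_i,\alpha_i')$ is independent of $(X_i,Y_i)$.
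\end{proof}

\section{Outline of our approach}\label{sec:outline}

Our main technical result rounds a pseudo-labeling with an \emph{additive} increase in cost.

\begin{theorem}\label{thm:round}
Fix an integer $a\ge4$, and let $P$ be a sufficiently large integer. Let $\mu$ be a pseudo-labeling of level $h=\lceil(\log P)^{10a^2}\rceil$ whose range $L$ is a power of two, and suppose that
\[
|V|L\le P,\qquad c(F)+1\le P,\qquad L\ge P^{10/a}.
\]
Then one can find a labeling of range between $L/P^{9/a}$ and $L$ and of cost less than $\cost(\mu)+1$, in which all extreme vertices of $\mu$ are extreme. The expected running time is $P^{O(h)}$ times a polynomial in the encoding length of the input.
\end{theorem}

For polynomially bounded integer costs, this implies Theorem~\ref{thm:main}. Indeed, guess $\Delta\in(\OPT/2,\OPT]$ and apply Lemma~\ref{lem:reduce}. Compute a pseudo-labeling of range $D$ and cost at most $B$, and round it with $P=n^{O(1)}$ and $a=O(1/\eps)$. The cost of the result is an integer less than $B+1$.

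Until the end of Section~\ref{sec:analysis}, we assume $|V|L\le P$ and $c(F)+1\le P$, and use the following parameters. Let $\Lambda$ be the least power of two with $\Lambda\ge\log^4P$, and let
\[
K=\Lambda^{a^2},\qquad\delta=P^{-10},\qquad\mathcal{T}=\{1,2,4,\dots\}\cap[1,1/\delta].
\]
The \emph{conflict} of $\mu$ at a label $\tau\in\{1,\dots,L-1\}$ is $\chi(\tau)=\chi^\vee(\tau)+\chi^\wedge(\tau)$, where
\[
\chi^\vee(\tau)=\sum_{T\in\mathcal{T}}\frac{\low_{\mu^{\vee T}}(\tau)}{T},\qquad
\chi^\wedge(\tau)=\sum_{T\in\mathcal{T}}\frac{\high_{\mu^{\wedge T}}(\tau)}{T}.
\]
We extend these functions additively to sets of labels. Let $M_i=\{\tau\in\mathbb{Z}:|\tau-L/2|\le iL/\Lambda\}$, and let $Q(\mu)=\chi(M_1)$ be the conflict of the central labels.

The next two propositions describe our two operations. In both, $\mu$ is a pseudo-labeling of level between $K^2+3$ and $h$ whose range $L\ge\Lambda^{a+1}$ is a power of two. Both need $P^{O(h)}$ arithmetic steps.

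\begin{proposition}[Uncrossing]\label{prop:exchange}
If $Q(\mu)\ge1/P$, then for any $\beta\ge0$ one can compute a pseudo-labeling $\mu'$ of the same level and of range $L/\Lambda$ with
\[
\cost(\mu')+\beta\Phi(\mu')\le\cost(\mu)+\beta\Phi(\mu)-Q(\mu)/\Lambda.
\]
\end{proposition}

\begin{proposition}[Decorrelation]\label{prop:decor}
One can sample a family $\mu'$ of local distributions, of range $L/\Lambda^{a+1}$ and with level lower by $K^2$, that is a pseudo-labeling with probability at least $1-P^{-9}$ and satisfies
\[
\E[\cost(\mu')]\le\cost(\mu)+\frac{Q(\mu)}{4\Lambda^{a-1}}+P^{-7},\qquad
\E[\Phi(\mu')]\le\frac{\Phi(\mu)}{K}+P^{-7}.
\]
\end{proposition}

Algorithm~\ref{alg:main} combines them. It charges a price $\beta$ per unit of covariance, and raises this price while keeping a positive \emph{slack} $S=B^*-\cost(\mu)-\beta\Phi(\mu)$.

\begin{algorithm}[ht]
\DontPrintSemicolon
$B^*=\cost(\mu)+1$, \quad $\beta=P^{-2}$\;
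\While{$\beta<4P$}{
$S=B^*-\cost(\mu)-\beta\Phi(\mu)$\;
\eIf{$Q(\mu)>\Lambda^{a-1}S$}{
Obtain $\mu'$ from Proposition~\ref{prop:exchange}.\;
}{
$\beta=\min\{K\beta,4P\}$\;
Sample $\mu'$ by Proposition~\ref{prop:decor} until it is a pseudo-labeling with $\cost(\mu')+\beta\Phi(\mu')\le B^*-S/4$.\;
}
$\mu=\mu'$\;
}
\Return $\hat\pi$, where $\hat\pi(v)=|\{\tau:\mu(A_{v,\tau})>1/2\}|$\;
\caption{Rounding a pseudo-labeling}\label{alg:main}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Initially $\Phi(\mu)\le P^2/4$, so $S\ge3/4$. The number of decorrelation steps is at most
\[
\left\lceil\frac{\log(4P^3)}{\log K}\right\rceil\le\frac{4\log P}{a^2\log\Lambda},
\]
and each divides $S$ by at most $4$. Together they divide $S$ by at most $3P/4$. Each uncrossing step multiplies $S$ by at least $\Lambda^{a-2}$. Thus $S\ge1/P$ throughout. Since also $S\le B^*\le P$, there are at most $2\log P/((a-2)\log\Lambda)$ uncrossing steps. The range therefore shrinks by a total factor of at most
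\[
P^{4(a+1)/a^2+2/(a-2)}\le P^{9/a}.
\]
In particular, it stays above $P^{1/a}\ge\Lambda^{a+1}$. The level drops by at most $K^2\log P\le h-K^2-3$. So the hypotheses of both propositions hold whenever they are used.

In a decorrelation step, the nonnegative variable $\cost(\mu')+\beta\Phi(\mu')$, with the updated $\beta$, has expectation at most
\[
B^*-S+S/4+(4P+1)P^{-7}\le B^*-S/2.
\]
By Markov's inequality, a sample is accepted with probability at least $S/(4B^*)-P^{-9}\ge P^{-3}$. There are $O(\log P)$ steps, and each combines $P^{O(1)}$ conditioned copies of the current pseudo-labeling. Encoding lengths of numbers thus grow by a factor of $P^{O(\log P)}$, and the claimed running time follows.

At the end, $\cost(\mu)+4P\,\Phi(\mu)<B^*\le P$. The probabilities with which the events differ from their majority values sum to at most $2\sum_A\Var_\mu(A)\le2\Phi(\mu)<1/2$. Hence, on any two vertices, $\mu$ agrees with $\hat\pi$ with probability at least $1-2\Phi(\mu)>0$. This shows that $\hat\pi$ is a labeling, that it keeps extreme vertices extreme, and that its cost is at most $\cost(\mu)+2\Phi(\mu)c(F)<B^*$.
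\end{proof}

\section{Turning conflict into savings}\label{sec:exchange}

Let $\nu_T=(\mu^{\vee T})^{\wedge2}$. The maximum and the minimum of two bits have the same sum as the bits themselves. Thus $2\mu^{\vee T}(A)=\mu^{\vee2T}(A)+\nu_T(A)$ for every event $A$. By induction, for every power of two $T$,
\begin{equation}\label{eq:mixture}
\mu(A)=\frac1T\,\mu^{\vee T}(A)+\sum_{T'<T}\frac1{2T'}\,\nu_{T'}(A),
\end{equation}
where $T'$ ranges over powers of two. The coefficients sum to one, and by linearity the same identity holds for $\cut(\tau)$. The savings come from using different windows for the different terms.

\begin{proof}[Proof of Proposition~\ref{prop:exchange}]
Let $k=|\mathcal{T}|=O(\log P)$. The conflict of all labels together is at most $4c(F)\le4P$, while $\chi(M_1)\ge1/P$. Since $(1+\frac1{2k})^{\Lambda/2-2}>4P^2$, there is an index $1\le i\le\Lambda/2-2$ with
\begin{equation}\label{eq:growth}
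\chi(M_{i+1}\setminus M_i)\le\chi(M_i)/(2k).
\end{equation}
Write $M_i=\{x,\dots,y\}$. We call $[x-L/\Lambda,x]$ the lower window and $[y,y+L/\Lambda]$ the upper window.

Fix $T\in\mathcal{T}$. With probability $1/T$, let $\mu'$ be the restriction of $\mu^{\vee T}$ to the lower window. For each $T'<T$, with probability $1/(2T')$, let $\mu'$ be the restriction of $\nu_{T'}$ to the upper window. By~\eqref{eq:window} and~\eqref{eq:telescope}, the costs of these choices are at most
\[
\cut_{\mu^{\vee T}}(y+1)+\sum_{\tau\le y}\high_{\mu^{\vee T}}(\tau)-\sum_{\tau\in M_i}\low_{\mu^{\vee T}}(\tau)
\quad\text{and}\quad
\cut_{\nu_{T'}}(y+1)+\sum_{\tau\in M_{i+1}\setminus M_i}\low_{\nu_{T'}}(\tau),
\]
respectively. If a maximum of labelings satisfies $\pi(u)<\pi(v)=\tau$, then so does a labeling that attains the maximum at $v$. Hence $\high_{\mu^{\vee T}}\le T\high_\mu$. Symmetrically, $\low_{\nu_{T'}}\le2\low_{\mu^{\vee T'}}$. With~\eqref{eq:mixture} we obtain
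\[
\E[\cost(\mu')]\le\cut_\mu(y+1)+\sum_{\tau\le y}\high_\mu(\tau)-\frac1T\sum_{\tau\in M_i}\low_{\mu^{\vee T}}(\tau)+\chi^\vee(M_{i+1}\setminus M_i).
\]
The first two terms count disjoint ways of violating an arc, so their sum is at most $\cost(\mu)$. Now choose $T\in\mathcal{T}$ uniformly at random, and with probability $1/2$ use the reflected construction instead. By~\eqref{eq:growth},
\[
\E[\cost(\mu')]\le\cost(\mu)-\frac{\chi(M_i)}{2k}+\frac{\chi(M_{i+1}\setminus M_i)}2\le\cost(\mu)-\frac{\chi(M_i)}{4k}\le\cost(\mu)-\frac{Q(\mu)}\Lambda.
\]

It remains to show $\E[\Phi(\mu')]\le\Phi(\mu)$, since the best of the $O(k)$ possible outcomes then has the required property. Let $\nu$ be the chosen pseudo-labeling before restriction, and let $A,A'$ be events. If one of them has variance zero under $\mu$, then $\Cov_\nu(A,A')=0$. Otherwise, we apply Lemma~\ref{lem:cov} to the pairs $(A,A')$, $(A,A)$, and $(A',A')$. All inputs of $\nu$ are copies of $\mu$, so the Cauchy--Schwarz inequality gives
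\[
|\Cov_\nu(A,A')|\le|\Cov_\mu(A,A')|\cdot\sqrt{\frac{\Var_\nu(A)\Var_\nu(A')}{\Var_\mu(A)\Var_\mu(A')}}\,.
\]
(This is a case of Witsenhausen's inequality~\cite{Wit75}.) By~\eqref{eq:mixture} and concavity, $\E[\Var_\nu(A)]\le\Var_\mu(A)$, and likewise for $A'$. Hence the square root has expectation at most one.
\end{proof}

\section{Algorithm proving Proposition~\ref{prop:decor}}\label{sec:alg}

Let $\kappa=2000\ln P$. For events $A$ and $C$, define
\[
d(A,C)=\mu(A\ne C),\qquad r(A)=\min\{\mu(A),1-\mu(A)\}+\delta,\qquad W_C=\frac{\kappa}{r(C)}\le P^{11}.
\]
The function $d$ satisfies the triangle inequality, and $|r(A)-r(C)|\le d(A,C)$. We say that $C$ is \emph{near} $A$ if $d(A,C)\le r(A)/10$, and \emph{far} from $A$ otherwise. If $C$ is near $A$, then
\begin{equation}\label{eq:near}
0.9\,r(A)\le r(C)\le1.1\,r(A)\qquad\text{and}\qquad d(A,C)\le r(C)/9.
\end{equation}
The \emph{neighborhood} $\mathcal{N}(C)$ is the set of all events $A$ such that $C$ is near $A$. It contains $C$.

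A \emph{$C$-copy} is a random pseudo-labeling obtained as follows. Condition $\mu$ on $C$, and choose $j\in\{0,\dots,K^2-1\}$ uniformly. Then, $j$ times, pick a uniformly random event of $\mathcal{N}(C)$, sample its value from the current pseudo-labeling, and condition on this value. The level drops by at most $K^2$. On average, a $C$-copy equals $\mu$ conditioned on $C$.

\begin{algorithm}[ht]
\DontPrintSemicolon
Choose $\theta\in[0,1]$ uniformly at random.\;
\ForEach{event $C$}{
Create a Poisson number of \emph{$C$-clauses}, with mean $\exp\big(W_C(\mu(C)-\theta)\big)$.\;
Let each $C$-clause be the minimum of a Poisson number of $C$-copies, with mean $2W_C\,\mu(C)$.\;
}
\Return the maximum of all clauses\;
\caption{The max-min formula. All clauses and copies are generated independently.}\label{alg:formula}
\end{algorithm}

Algorithm~\ref{alg:formula} glues such copies together. We call $C$ the \emph{center} of its clauses and copies. An empty maximum is the constant $0$ and an empty minimum is the constant $L$. So the output is a pseudo-labeling, unless it is one of these two constants. The \emph{min-max formula} is obtained by reflecting $\mu$, running Algorithm~\ref{alg:formula} with $1-\theta$ in place of $\theta$, and reflecting back.

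Let $L'=L/\Lambda^{a+1}$. The set $M_1$ contains $\Lambda^a$ disjoint intervals of $2L'$ labels. We choose one of them, $J=\{\sigma-L',\dots,\sigma+L'-1\}$, with
\begin{equation}\label{eq:J}
\chi(J)\le Q(\mu)/\Lambda^a.
\end{equation}
The family $\mu'$ of Proposition~\ref{prop:decor} is now determined by a fair coin. It is either the max-min formula restricted to $[\sigma-L',\sigma]$, or the min-max formula restricted to $[\sigma-1,\sigma-1+L']$.

As stated, the formulas can have exponentially many clauses. We analyze them in this form, and show at the end of the next section that polynomially many clauses suffice.

\section{Analysis of the algorithm}\label{sec:analysis}

Let $\nu$ be the chosen formula before restriction. In this section, $\Pr$ refers to first generating $\nu$ and then sampling from it the labels of the one or two vertices under consideration. For such probabilities, the $C$-copies behave like independent samples of $\mu$ conditioned on $C$.

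Fix $\theta$, and consider the max-min formula. An event $A$ holds in a $C$-clause with probability $\exp(-2W_C\,\mu(C\setminus A))$. Because $\mu(C)-2\mu(C\setminus A)=\mu(A)-d(A,C)$, the number of $C$-clauses in which $A$ holds is Poisson with mean
\[
\lambda_C(A)=\exp\big(W_C(y-d(A,C))\big),\qquad\text{where } y=\mu(A)-\theta.
\]
Let $\Psi_A(y)=\sum_C\exp(W_C(y-d(A,C)))$. Reflection complements events, and so preserves $d$ and $r$. Therefore,
\begin{equation}\label{eq:mirror}
\Pr[A\mid\theta]=\begin{cases}1-e^{-\Psi_A(y)}&\text{for the max-min formula,}\\ e^{-\Psi_A(-y)}&\text{for the min-max formula.}\end{cases}
\end{equation}
The first lemma shows that $A$ is essentially decided unless $\theta$ is close to $\mu(A)$, and that in this case only near centers matter.

\begin{lemma}\label{lem:sharp}
Let $A$ be an event and $r=r(A)$.
\begin{enumerate}
\item[(i)] If $y\ge r/40$, then $\Psi_A(y)\ge\lambda_A(A)\ge P^{50}$.
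\item[(ii)] If $y\le-r/40$, then $\Psi_A(y)\le P^{-49}$.
\item[(iii)] If $y\le r/20$, then the centers far from $A$ contribute at most $P^{-49}$ to $\Psi_A(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds because $e^{\kappa/40}=P^{50}$. For the other parts, write $d=d(A,C)$ and use $W_C\ge\kappa/(r+d)$. In (ii), each exponent is at most $-\kappa(r/40+d)/(r+d)\le-\kappa/40$. In (iii), we have $d>r/10$, so each exponent is at most $-\kappa(d-r/20)/(r+d)\le-\kappa/22$. There are at most $P$ centers.
\end{proof}

Each formula on its own is biased, but the coin removes the bias.

\begin{lemma}\label{lem:unbiased}
Every event $A$ satisfies $|\E[\nu(A)]-\mu(A)|\le\delta$.
\end{lemma}
\begin{proof}
Let $\varphi(y)$ be the average of the two expressions in~\eqref{eq:mirror}. Then
\[
\E[\nu(A)]-\mu(A)=\int_{\mu(A)-1}^{\mu(A)}\big(\varphi(y)-\mathbf{1}[y>0]\big)\,dy.
\]
Since $\varphi(y)+\varphi(-y)=1$, the integrand is odd for $y\neq0$, and the part with $|y|\le r(A)-\delta$ cancels. In the remaining interval, the points with $|y|<r(A)/40$ have measure at most $\delta/40$. At all other points, the integrand has absolute value at most $P^{-49}$ by Lemma~\ref{lem:sharp}.
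\end{proof}

This controls the term $\cut$ in~\eqref{eq:window}. The next lemma bounds the other term by the conflict. Let $\chi_e(\tau)$ be the coefficient of $c(e)$ in $\chi(\tau)$.

\begin{lemma}\label{lem:corner}
For every soft arc $e=(u,v)$ and every $\tau\in\{1,\dots,L-1\}$, the max-min formula satisfies
\[
\Pr[\pi(u)<\pi(v)=\tau]\le O(\kappa^2)\,\chi_e(\tau)+P^{-49}.
\]
\end{lemma}
\begin{proof}
Let $A=A_{v,\tau}$, $A_1=A_{v,\tau+1}$, and $A_2=A_{u,\tau}$. Both $A_1$ and $A_2$ imply $A$. We must bound the probability that $A$ holds while $A_1$ and $A_2$ fail. Put
\[
r=r(A),\qquad g_i=\mu(A\setminus A_i),\qquad g=\min\{g_1,g_2\},\qquad \bar g=\max\{g_1,g_2\},
\]
and let $j$ be the probability under $\mu$ that $e$ is violated and one of its ends has label $\tau$. The terms with $T=1$ in the definition of conflict show that $j\le\chi_e(\tau)$. We first prove
\begin{equation}\label{eq:corner}
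\Pr[\pi(u)<\pi(v)=\tau]\le O(\kappa^2)\Big(j+\frac{g_1g_2}{r+g_1+g_2}\Big)+P^{-49}.
\end{equation}

Apply Lemma~\ref{lem:sharp}(ii) to $A$, and Lemma~\ref{lem:sharp}(i) to an event $A_i$ with $g_i=g$. This shows that, given $\theta$, the probability in question is at most $P^{-49}$ unless
\begin{equation}\label{eq:thetarange}
-r/40\le\mu(A)-\theta\le g+(r+g)/40.
\end{equation}
If $g\ge r/50$, then these values of $\theta$ have measure $O(g)=O(g_1g_2/(r+g_1+g_2))$, which gives~\eqref{eq:corner}.

If $g<r/50$, then the values of $\theta$ in~\eqref{eq:thetarange} have measure at most $r$, and Lemma~\ref{lem:sharp}(iii) applies to them. So, except with probability $P^{-49}$, the event $A$ holds in no clause with a far center. Consider the first clause with a near center $C$ in which $A$ holds, if there is one. The samples of its copies form a Poisson process whose intensity is $2W_C\,\mu$, restricted to $C\cap A$. Both $A_1$ and $A_2$ have to fail in this clause. This requires a sample in $A\setminus(A_1\cup A_2)$, or a sample in each of the disjoint sets $A_2\setminus A_1$ and $A_1\setminus A_2$. The probability of this is at most
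\[
2W_C\,j+2W_C\,g\cdot\min\{1,2W_C\,\bar g\}.
\]
We multiply by $r$, use $W_C\le2\kappa/r$ from~\eqref{eq:near}, and note that $g\min\{1,\bar g/r\}\le3g_1g_2/(r+g_1+g_2)$. This proves~\eqref{eq:corner}.

To compare the right-hand side with the conflict, let
\begin{align*}
f_1&=\mu(\pi(u)=\pi(v)=\tau),& p_-&=\mu(\pi(v)<\tau),\\
f_2&=\mu(\pi(u)<\tau<\pi(v)),& p_+&=\mu(\pi(u)>\tau).
\end{align*}
Then $p_-+p_++f_1+f_2+j=1$ and $f_i\le g_i\le f_i+j$. The fraction in~\eqref{eq:corner} is $1$-Lipschitz in each $g_i$, so it suffices to show that $f_1f_2/(r+f_1+f_2)=O(\chi_e(\tau))$.

Let $T$ be the largest power of two not exceeding $\max\{2,1/(2(1-p_-+\delta))\}$. Then $T\in\mathcal{T}$ and $p_-^{T-2}\ge1/2$. Suppose that among $T$ copies of $\mu$, one has the outcome counted by $f_1$, one has the outcome counted by $f_2$, and all others have $\pi(v)<\tau$. Then their maximum satisfies $\tau=\pi(u)<\pi(v)$. Hence
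\[
\chi_e(\tau)\ge\frac{T(T-1)f_1f_2\,p_-^{T-2}}{T}\ge\frac{f_1f_2}{16(1-p_-+\delta)}.
\]
By reflection, the same bound holds with $p_+$ in place of $p_-$. Now $\mu(A)=1-p_-$. If $r=1-p_-+\delta$, we are done. Otherwise $r=p_-+\delta$, so $1-p_++\delta=r+f_1+f_2+j$, and
\[
\frac{f_1f_2}{r+f_1+f_2}\le\frac{f_1f_2}{r+f_1+f_2+j}+j\le17\chi_e(\tau).\qedhere
\]
\end{proof}

We now turn to the purpose of the construction.

\begin{lemma}\label{lem:phi}
$\E[\Phi(\nu)]\le\Phi(\mu)/K+2P^{-8}$.
\end{lemma}
\begin{proof}
By reflection, it suffices to consider the max-min formula. Fix an event $A$, and let $\Phi_A=\sum_{A'}|\Cov_\mu(A,A')|$. We start with two estimates for a center $C$ near $A$ with $\mu(C)>0$.

First, the size of $\mathcal{N}(C)$ is controlled by $\Phi_A$. For $A'\in\mathcal{N}(C)$, we have $d(A,A')\le2r(C)/9\le r(A)/4$ by~\eqref{eq:near}. Thus
\[
\Cov_\mu(A,A')\ge\Var_\mu(A)-d(A,A')\ge\frac{r(A)-\delta}2-\frac{r(A)}4 .
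\]
Summing over $A'\in\mathcal{N}(C)$ yields
\begin{equation}\label{eq:size}
r(A)\,|\mathcal{N}(C)|\le4\Phi_A+2\delta P.
\end{equation}

Second, a $C$-copy $\rho$ has small covariances within $\mathcal{N}(C)$. This is the usual argument of global correlation rounding. After conditioning on $C$, each $A'\in\mathcal{N}(C)$ has variance at most $\mu(C\setminus A')/\mu(C)\le v_C$, where $v_C=r(C)/(9\mu(C))$. Further conditioning does not increase expected variances. Conditioning on the value of $A'$ lowers the expected variance of $A$ by exactly $\Cov(A,A')^2/\Var(A')$, where $0/0=0$. Over $K^2$ successive steps, these decreases sum to at most $v_C$, and $\rho$ stops before a uniformly random one of the steps. So, for a uniformly random $A'\in\mathcal{N}(C)$,
\begin{equation}\label{eq:gcr}
\E|\Cov_\rho(A,A')|\le\sqrt{\E\Big[\frac{\Cov_\rho(A,A')^2}{\Var_\rho(A')}\Big]\cdot\E[\Var_\rho(A')]}\le\frac{v_C}{K}.
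\end{equation}

Given the formula and all its copies, let $I_\rho(A)$ be the probability that the copy $\rho$ is pivotal for the value of $A$. It depends only on the other copies. Lemma~\ref{lem:cov} gives
\begin{equation}\label{eq:covsum}
|\Cov_\nu(A,A')|\le\sum_\rho\min\{I_\rho(A),I_\rho(A')\}\cdot|\Cov_\rho(A,A')|.
\end{equation}
A copy is pivotal if and only if $A$ holds in all other copies of its clause, and in no other clause. Recall the following property of a Poisson number, with mean $\lambda$, of independent and identically distributed objects. The expected sum over all objects of a function of that object and of the others equals $\lambda$ times the expected value of the function for one additional object. Applying this to clauses and then to copies, we get for every center $C$ and every function $X\ge0$ of a $C$-copy
\begin{equation}\label{eq:mecke}
\E\Big[\sum_{C\text{-copies }\rho}I_\rho(A)X(\rho)\Bigm|\theta\Big]=2W_C\,\mu(C)\,\lambda_C(A)\,e^{-\Psi_A(y)}\,\E[X].
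\end{equation}

Take $X=1$ and sum over the centers far from $A$. The result is at most $2P^{11}\cdot P^{-49}$. For $y\le r(A)/20$ this follows from Lemma~\ref{lem:sharp}(iii), and otherwise from Lemma~\ref{lem:sharp}(i) and $\Psi e^{-\Psi}\le1/\Psi$. Consequently, the copies whose center is far from $A$ or from $A'$ contribute at most $4P^{-38}$ to the expectation of~\eqref{eq:covsum}.

For all other copies, the center $C$ is near $A$ and $A'\in\mathcal{N}(C)$. We sum over $A'$ and apply~\eqref{eq:mecke} with $X(\rho)=\sum_{A'\in\mathcal{N}(C)}|\Cov_\rho(A,A')|$. By~\eqref{eq:gcr}, \eqref{eq:near}, and~\eqref{eq:size},
\[
2\mu(C)\,\E[X]\le\frac{2r(C)|\mathcal{N}(C)|}{9K}\le\frac{\Phi_A+\delta P}{K}.
\]
Moreover, $\sum_CW_C\lambda_C(A)$ is the derivative $\Psi_A'(y)$. Hence
\[
\E\sum_{A'}|\Cov_\nu(A,A')|\le\frac{\Phi_A+\delta P}{K}\int_{-\infty}^\infty\Psi_A'(y)e^{-\Psi_A(y)}\,dy+4P^{-37}=\frac{\Phi_A+\delta P}{K}+4P^{-37}.
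\]
Summing over the at most $P$ events $A$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decor}]
Lemma~\ref{lem:unbiased}, applied to $A_{s,1}$ and $A_{t,1}$, shows that $\nu$ is a constant with probability at most $2\delta$. Lemma~\ref{lem:phi} bounds $\E[\Phi(\mu')]$.

By~\eqref{eq:window}, the cost of $\mu'$ is at most $\cut_\nu(\sigma)+\sum_{\tau\in J}\high_\nu(\tau)$ for the max-min formula, and at most $\cut_\nu(\sigma)+\sum_{\tau\in J}\low_\nu(\tau)$ for the min-max formula. The windows were chosen so that the first term has the same form in both cases. By Lemma~\ref{lem:unbiased}, its expectation is at most $\cut_\mu(\sigma)+2\delta P\le\cost(\mu)+2P^{-9}$. By Lemma~\ref{lem:corner}, its reflection, and~\eqref{eq:J}, the second term has expectation at most
\[
O(\kappa^2)\frac{Q(\mu)}{\Lambda^a}+P^{-47}\le\frac{Q(\mu)}{4\Lambda^{a-1}}+P^{-47}.
\]

It remains to make the formula small. We keep only the first $e^{2\kappa}=P^{O(1)}$ clauses of each center, and claim that this changes the value of any event $A$ with probability at most $2P^{-49}$. If $y\ge r(A)/40$, then by Lemma~\ref{lem:sharp}(i) there is an $A$-clause except with probability $P^{-50}$, and then $A$ holds both before and after the change. If $y<r(A)/40$, then by Lemma~\ref{lem:sharp}(iii) the far centers matter with probability at most $P^{-49}$. Each near center has at most $e^\kappa$ clauses in expectation, by~\eqref{eq:near}, and so loses a clause with probability at most $e^{-\kappa}$. This proves the claim.

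Similarly, we can limit the clauses to $P^{O(1)}$ copies, and sample $\theta$ and the Poisson variables with finite precision, while changing the distribution of the formula by at most $P^{-49}$ in total variation. Together, these modifications change the expected cost, the expected total covariance, and the probability of a constant output by $O(P^{-47})$. The bounds of the proposition follow.
\end{proof}

\section{Arbitrary interdiction costs}\label{sec:costs}

Consider the labeling instance of Lemma~\ref{lem:reduce}, and let $m=|F|$. We use the following theorem of Frank and Tardos~\cite{FT87}. Given $w\in\mathbb{Q}^k$ and a positive integer $N$, one can compute in polynomial time a vector $\bar w\in\mathbb{Z}^k$ with $\|\bar w\|_\infty\le2^{4k^3}N^{k(k+2)}$, such that $w\cdot z$ and $\bar w\cdot z$ have the same sign for all $z\in\mathbb{Z}^k$ with $\|z\|_1<N$. We apply it to $(c,B)$ with $N=m+2$. This does not change which labelings respect the budget, so we may assume $\log c(F)=n^{O(1)}$.

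The costs may still be exponentially large. However, an arc whose ends are both extreme behaves as in an ordinary cut problem, and can be handled by linear programming duality. For a pseudo-labeling $\nu$, let $\gamma(\nu)$ be the largest cost of a soft arc that is violated with positive probability and has an end that is not extreme, with $\gamma(\nu)=0$ if there is no such arc. We first create slack comparable to $\gamma(\nu)$, and then rescale.

Our relaxation asks for a pseudo-labeling $\mu_0$ of range $5D$ and level $h+3$ such that
\begin{equation}\label{eq:LP}
\text{every conditioning of $\mu_0$ on the labels of at most three vertices has cost at most $B$.}
\end{equation}
After clearing denominators, these are linear constraints. They are feasible if $\Delta\le\OPT$.

\begin{lemma}\label{lem:slack}
There is a number $Z=n^{O(1)}$ such that, given $\mu_0$, one can compute in $n^{O(h)}$ arithmetic steps either a labeling of range $D$ and cost at most $B$, or a pseudo-labeling $\nu$ of range $D$ and level $h$ with $\cost(\nu)\le B-\gamma(\nu)/Z$.
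\end{lemma}
\begin{proof}
Let $Z_1=|V|^2(5D+1)^2$, let $T$ be the least power of two with $2c(F)e^{-T/Z_1}\le1/4$, and let $Z_2=8Tm$ and $Z=Z_1^2Z_2$. Let $\mu$ be the uniform mixture of all conditionings of $\mu_0$ on the labels of two vertices. Every outcome on two vertices has probability either zero or at least $1/Z_1$ under $\mu$. By~\eqref{eq:LP}, $\mu$ has cost at most $B$, even after conditioning on a statement about one label.

For $j=1,\dots,5$, let $I_j=[(j-1)D,jD]$, and let $\gamma_j$ be the value of $\gamma$ for the restriction of $\mu$ to $I_j$. Conditioning and taking maxima or minima of copies do not increase $\gamma_j$. We can return the restriction of $\mu$ to $I_j$ if $\gamma_j=0$. We can also return it if some arc of cost at least $\gamma_j/Z_2$ is, with positive probability, violated before but not after the restriction. So we assume for all $j$ that $\gamma_j>0$ and that, under $\mu$,
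\begin{equation}\label{eq:heavy}
\text{if an arc $(u,v)$ of cost at least $\gamma_j/Z_2$ is violated, then $\pi(u)<jD$ and $\pi(v)>(j-1)D$.}
\end{equation}

\emph{Case 1: $\gamma_2,\gamma_4\le Z_2\gamma_3$.} Take two independent copies of $\mu$. Restrict their maximum to $I_2$ and their minimum to $I_4$. An arc violated in neither copy is violated in neither result. Suppose that an arc is violated in exactly one copy, and that both its ends have label $\tau$ in the other. Then it can be violated in the first result only if $\tau<2D$, and in the second only if $\tau>3D$. So no arc is violated in more results than copies.

Let $e=(u,v)$ attain $\gamma_3$. By~\eqref{eq:heavy} for $j=2,4$, it is not violated when one of its ends has a label strictly between $2D$ and $3D$. Thus $2D<\pi(u)=\pi(v)<3D$ has probability at least $1/Z_1$, as does the violation of $e$. With probability at least $2/Z_1^2$, the arc $e$ is therefore violated in one copy and in neither result. Hence one of the two results has cost at most $B-\gamma_3/Z_1^2\le B-\max\{\gamma_2,\gamma_4\}/Z$, and we return it.

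\emph{Case 2: $\gamma_2>Z_2\gamma_3$.} (The case $\gamma_4>Z_2\gamma_3$ is its reflection.) Let $e=(u,v)$ attain $\gamma_2$. By~\eqref{eq:heavy} for $j=3$, both $\pi(u)<2D<\pi(v)$ and $D<\pi(u)<2D$ have positive probability. Let $\rho$ be $\mu$ conditioned on $\pi(u)<2D$, and let $\hat\pi(w)$ be the largest label of $w$ in the support of $\rho$. Then $\hat\pi$ is a labeling with $D<\hat\pi(u)<2D<\hat\pi(v)$.

Thus $e$ is counted in $\cut_{\hat\pi}(2D+1)$, but is not violated in the restriction of $\hat\pi$ to $I_1$. Conversely, suppose that $(u',v')$ is violated in this restriction but not counted in $\cut_{\hat\pi}(2D+1)$. Then $\hat\pi(u')<\hat\pi(v')\le2D$. The arc is violated under $\rho$ whenever $\pi(v')=\hat\pi(v')$, so its cost is below $\gamma_3$ by~\eqref{eq:heavy}. Hence the restriction costs at most $\cut_{\hat\pi}(2D+1)-\gamma_2+m\gamma_3$. If this is at most $B$, we return it.

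Otherwise $\cut_{\hat\pi}(2D+1)>B+\gamma_2/2$. Under $\rho^{\vee T}$, each vertex $w$ has label $\hat\pi(w)$ except with probability $e^{-T/Z_1}$. Since $\gamma_2\ge1$, the choice of $T$ gives $\cut_{\rho^{\vee T}}(2D+1)\ge B+\gamma_2/4$. On the other hand, $\cut_\rho(2D+1)\le B$. By~\eqref{eq:mixture}, one of the pseudo-labelings $(\rho^{\vee T'})^{\wedge2}$ has
\[
\cut(2D+1)\le B-\frac{\gamma_2}{4T}\le B-2m\gamma_3.
\]
By~\eqref{eq:window}, its restriction to $I_3$ costs at most $B-2m\gamma_3+m\gamma_3\le B-\gamma_3$, and we return it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We try all powers of two $\Delta$ up to the total length of all edges, and keep the best solution found. One of these values lies in $(\OPT/2,\OPT]$. By Lemma~\ref{lem:reduce}, it therefore suffices to find a labeling of range at least $D/n^\eps$ and cost at most $B$ whenever~\eqref{eq:LP} is feasible. We may assume that Lemma~\ref{lem:slack} returns a pseudo-labeling $\nu$. Let $\gamma=\gamma(\nu)$, and let $X\ni s,t$ be the set of its extreme vertices.

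Turn every soft arc that $\nu$ never violates into a hard arc of length $0$. Split the other soft arcs into the set $F_X$ of those with both ends in $X$ and the rest $F'$, so that $c(F')\le m\gamma$. For $x,y\in X$, write $x\preceq y$ if $\nu(\pi(x)\le\pi(y))=1$, and add a hard arc $(y,x)$ of length $0$ for each such pair. Then $\nu$ is still a pseudo-labeling. Consider the linear program
\[
g^*=\min\Big\{g(z)=\sum_{(u,v)\in F_X}c(u,v)(z_v-z_u)\;\Big|\;z\in\mathbb{R}^X,\ z_s=0,\ z_t=1,\ z_x\le z_y\text{ for }x\preceq y\Big\}.
\]
Its constraint matrix is totally unimodular, and $s\preceq x\preceq t$ for all $x\in X$, so it has an optimal solution $z^*\in\{0,1\}^X$. The point $z_x=\nu(\pi(x)=D)$ is feasible, so $g^*\le B$.

Suppose first that $g^*+c(F')\le B$. Label each vertex by its distance from $\{x\in X:z^*_x=0\}$ along hard arcs, truncated at $D$. If there is a path of hard arcs of length less than $D$ from $x\in X$ to $y\in X$, then $y\preceq x$; this follows by induction along the path, using the distributions of $\nu$ on triples. Hence every $y\in X$ with $z^*_y=1$ gets label $D$. We have found a labeling of range $D$ and cost at most $g^*+c(F')\le B$.

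Otherwise $0\le B-g^*<m\gamma$. By duality, we can compute numbers $f_{xy}\ge0$ such that
\[
g(z)=g^*+\sum_{x\preceq y}f_{xy}(z_y-z_x)\qquad\text{whenever } z_s=0\text{ and }z_t=1.
\]
Replace $F_X$ by soft arcs $(x,y)$ of cost $f_{xy}$, and replace the budget by $B-g^*$. This lowers the cost of $\nu$, and of every labeling in which $X$ is extreme, by exactly $g^*$. Next, reduce every cost above $m\gamma$ to $m\gamma$, which does not change which labelings respect the budget. Finally, multiply the costs and the budget by $Z/\gamma$. Now the cost of $\nu$ is at least one below the budget, and the soft arcs have total cost at most $(m+|V|^2)mZ=n^{O(1)}$.

We can thus apply Theorem~\ref{thm:round} with some $P=n^{O(1)}$ whose exponent does not depend on $\eps$. We choose $a=O(1/\eps)$ such that $P^{10/a}\le n^\eps\le D$, which determines $h=(\log n)^{O(1/\eps^2)}$. The resulting labeling has range at least $D/n^\eps$, keeps $X$ extreme, and respects the modified budget. So its original cost is at most $B$. The expected running time is $n^{O(h)}$ times a polynomial in the input length.
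\end{proof}

This proof also shows that the largest tested value $\Delta$ for which~\eqref{eq:LP} is feasible satisfies $\OPT/2<\Delta\le10n^\eps\OPT$. It can be computed deterministically in quasi-polynomial time for every fixed $\eps>0$, which proves Corollary~\ref{cor:nohard}.

\end{document}
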